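\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{corollaryLetter}[theoremLetter]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{recollection}[lemma]{Recollection}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
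\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Coalg}{Coalg}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\TAQ}{TAQ}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\colim}{colim}

\title{The Goodwillie tower of the Bousfield--Kuhn functor on H-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
At every prime and every height $n\geq 1$, the Goodwillie tower of the telescopic Bousfield--Kuhn functor converges on all connected finite-dimensional H-spaces and on all double loop spaces.
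At odd primes, the $K(n)$-local tower converges on all H-spaces, with no hypothesis of finiteness, connectivity or associativity.
In particular, the Behrens--Rezk comparison map is an equivalence for every connected finite H-space.
Kjaer and van Nigtevecht had proved this at height~$1$ and odd primes, for simply connected finite H-spaces with associative rational homology.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a height $n\geq 1$.
The Bousfield--Kuhn functor $\Phi_n$ sends a pointed space to a $T(n)$-local spectrum that records its $v_n$-periodic homotopy groups \cite{Kuh08}.
Write $\Phi_{K(n)}=L_{K(n)}\Phi_n$.
A space $X$ is \emph{$\Phi_n$-good} if the map $\Phi_nX\to\lim_k P_k\Phi_nX$ to the limit of the Goodwillie tower is an equivalence, and \emph{$\Phi_{K(n)}$-good} if the same holds for $\Phi_{K(n)}$.
The two notions agree when $n=1$.

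Goodness decides whether periodic homotopy can be recovered from cochains.
If $L_{K(n)}\Sigma^\infty_+X$ is $K(n)$-locally dualisable, then $X$ is $\Phi_{K(n)}$-good if and only if the comparison map
\[
    c_X\colon \Phi_{K(n)}X\to \TAQ_{\Sph_{K(n)}}\bigl(\Sph_{K(n)}^{X_+}\bigr)^\vee
\]
of Behrens and Rezk \cite{BR20} is an equivalence \cite[Cor.~7.15]{Heu20}.

Spheres are good by Arone and Mahowald \cite{AM99}, and the special unitary and symplectic groups are $\Phi_{K(n)}$-good by \cite{BR20}.
Wedges of spheres are not good, by Brantner and Heuts \cite{BH}.
For $n=1$ and $p$ odd, Kjaer \cite{Kja} proved goodness for simply connected H-spaces with associative rational homology and finitely generated $\Z_{(p)}$-homology.
Van Nigtevecht \cite{vN} reproved this by giving a presentation of their K-theory cochains.
Both proofs depend on Bousfield's calculation of $\Phi_1X$ \cite{Bou99}, which is particular to height~$1$.
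It is expected that all loop spaces are good; see \cite{BM} and the introduction of \cite{Hei}, where Heine interprets this statement as a chromatic Milnor--Moore theorem.
Since a connected H-space $X$ is a retract of $\Omega\Sigma X$, the expectation extends to H-spaces.
A related Whitehead theorem for H-spaces appears in \cite{BHS}.

\subsection{Convergence on H-spaces}

Our first result is telescopic and holds at all primes.

\begin{theoremLetter}\label{thm:A}
Let $p$ be any prime and let $n\geq1$.
A pointed space is both $\Phi_n$-good and $\Phi_{K(n)}$-good if it is
\begin{itemize}
\item[\upshape(a)] a connected H-space of finite Lusternik--Schnirelmann category, or
\item[\upshape(b)] a homotopy commutative loop space.
\end{itemize}
\end{theoremLetter}

\begin{example}
Part (a) covers every connected finite-dimensional H-space, and so every connected Lie group, including at its torsion primes.
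It also covers a simply connected H-space $X$ whose $\Z_{(p)}$-homology vanishes in high degrees.
Indeed, $X_{(p)}$ is then equivalent to a finite-dimensional complex, and $X\to X_{(p)}$ induces an equivalence on $\Phi_n$ and on its Goodwillie layers.
Part (b) covers every double loop space.
\end{example}

Our second result removes all conditions on the H-space.

\begin{theoremLetter}\label{thm:B}
Let $p$ be odd and let $n\geq 1$.
Then every H-space is $\Phi_{K(n)}$-good; in particular, every H-space is $\Phi_1$-good.
Moreover, there is an integer $k$, depending only on $p$ and $n$, such that $K(n)_*\Phi_nX\to K(n)_*P_k\Phi_nX$ is injective for all H-spaces $X$.
\end{theoremLetter}

A $K(n)$-local spectrum is dualisable exactly when its $K(n)$-homology has finite rank \cite[Thm.~8.6]{HS99}.
The criterion of \cite{Heu20} quoted above therefore gives the following.

\begin{corollaryLetter}
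The comparison map $c_X$ is an equivalence, at all primes and heights, for every connected finite H-space $X$.
If $p$ is odd, it is an equivalence for every H-space $X$ such that $K(n)_*X$ has finite rank.
\end{corollaryLetter}

\begin{remark}
The expectation for arbitrary loop spaces is not settled in full here.
Beyond the cases in Theorem~\ref{thm:A}, we leave open the prime $2$, and the telescopic statement for $n\geq2$.
The proof of Theorem~\ref{thm:B} uses both the K\"unneth isomorphism for $K(n)$ and its homotopy commutativity.
Also, the results of \cite{vN} apply to certain spaces that are not assumed to be H-spaces, and we do not treat those.
\end{remark}

\subsection{Commuting the tower with loops}

Regarded as a pro-object, the Goodwillie tower preserves finite products, but it need not commute with $\Omega$.
We measure this failure by a pro-spectrum $D(X)$, and show in \S\ref{sec:prelim} that $X$ is good as soon as all $D(\Omega^iX)$ are acyclic.
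We prove acyclicity by showing that the action of the sphere spectrum on $D(X)$ factors through $H\Z$.
For Theorem~\ref{thm:A}, this is because commutator words $X^q\to X$ act trivially on $D$ (\S\ref{sec:finite}).
For Theorem~\ref{thm:B}, it holds after a localisation, because the fibre of the Eilenberg--Moore map is formally \'etale (\S\ref{sec:general}).

Several ideas come from earlier work.
That error terms of this kind are generalised Eilenberg--MacLane objects is the theme of Bousfield's key lemma \cite{Bou94} and of Dror Farjoun and Smith \cite{DFS95}.
The description of $\Phi_n$ by iterated loop spaces in \S\ref{ssec:tower} goes back to Kuhn \cite{Kuh08}.
The analysis of spectral sequences of Hopf algebras in \S\ref{sec:general} follows the pattern of Moore and Smith \cite{MS68} and Bousfield \cite{Bou96}.
Pro-convergence of the Eilenberg--Moore spectral sequence in Morava K-theory was studied by Bauer \cite{Bau}.
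We also understand that Brantner, Hahn, Heuts and Yuan have work in progress on goodness of loop spaces.
We have not seen it, and it may overlap with Theorem~\ref{thm:A}(b).

\subsection{Conventions and notation}

We work with $\infty$-categories, and enlarge the universe when forming categories of ind- or pro-objects.
An H-space is a pointed space with a multiplication that is unital up to homotopy.
We write $\Phi=\Phi_n$.
This functor preserves finite limits and satisfies $P_1\Phi\simeq L_{T(n)}\Sigma^\infty$; see \cite{Kuh08,Heu20}.

Fix a finite spectrum $V$ of type $n$ and a $v_n$-self map $v\colon\Sigma^dV\to V$, with $d$ so large that $[\Sigma^dV,V\otimes H\Z]=0$.
We take $T(n)=v^{-1}V\simeq V\otimes L_{T(n)}\Sph$.
The letter $E$ stands for either $T(n)$ or $K(n)$.
In both cases $E\otimes v$ is an equivalence.
Moreover, coevaluation $E\to E\otimes V\otimes V^\vee$ is split injective, because $E$ is a retract of a spectrum of the form $V\otimes Z$.
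The functor $E\otimes P_k\Phi$ does not depend on whether $P_k$ is formed in spectra or in local spectra.

\section{Preliminaries on pro-spectra}\label{sec:prelim}

In \S\ref{ssec:coalg} we define the pro-spectrum $D(X)$.
In \S\ref{ssec:tower} we relate it to the Goodwillie tower and obtain the convergence criterion used for both theorems.

\subsection{Coalgebras and their primitives}\label{ssec:coalg}

Let $\cC$ be a stable symmetric monoidal $\infty$-category with biexact tensor product.
Then $\Pro(\cC)^{\mathrm{op}}=\Ind(\cC^{\mathrm{op}})$ is presentably symmetric monoidal.
Let
\[
    \Coalg(\cC)=\CAlg^{\mathrm{aug}}\bigl(\Pro(\cC)^{\mathrm{op}}\bigr)^{\mathrm{op}}
\]
be the $\infty$-category of coaugmented cocommutative coalgebras in $\Pro(\cC)$.
Its finite products are tensor products, and its totalisations are computed in $\Pro(\cC)$.
In particular, its pullbacks are given by cobar constructions.
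The totalisation in $\Pro(\cC)$ of a cosimplicial object of $\cC$ is the tower $\{\Tot_s\}_s$.

Write $\overline N$ for the reduced part of a coalgebra $N$, and set
\[
    \Prim N=\lim_m\Sigma^m\,\overline{\Omega^mN}\in\Pro(\cC),
\]
with loops formed in $\Coalg(\cC)$.
On opposite categories this is the formula for the linearisation of the augmentation ideal functor \cite[\S6.1.1]{HA}, that is, for $\TAQ$.
Hence $\Prim$ preserves finite limits.
It commutes with symmetric monoidal, limit-preserving functors between pro-categories.

\begin{definition}
For a pointed space $X$, let $CX=\Sigma^\infty_+X\in\Coalg(\Sp)$ and $\cF X=\Prim CX$.
For a map $u$ of pointed spaces, let
\[
    D(u)=\fib\bigl(\cF(\fib u)\to\fib\cF(u)\bigr).
\]
We write $D(X)=D(*\to X)$.
Thus $D(X)=\Prim N(X)$, where $N(X)$ is the fibre in $\Coalg(\Sp)$ of the Eilenberg--Moore map $C\Omega X\to\Omega CX$.
\end{definition}

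The functors $C$, $\cF$ and $X\mapsto D(X)$ preserve finite products.
Our vanishing results all come from the following observation.

\begin{lemma}\label{lem:HZ}
Let $g\colon P\to P'$ be a map in a stable $\infty$-category.
If the corresponding map $\Sph\to\map(P,P')$ extends over $H\Z$, then $v\otimes g\colon \Sigma^dV\otimes P\to V\otimes P'$ is null.
\end{lemma}
\begin{proof}
The adjoint $\Sigma^dV\to V\otimes\map(P,P')$ factors through $V\otimes H\Z$.
\end{proof}

\subsection{The Goodwillie tower}\label{ssec:tower}

\begin{lemma}\label{lem:assembly}
There is an integer $m_0$ such that, for every reduced functor $G\colon\cS_*\to\Sp$ with $P_1G=0$, the natural transformation $E\otimes G\Omega^{m_0}\to E\otimes\Omega^{m_0}G$ is null.
\end{lemma}
\begin{proof}
For $m_0$ large, the spectrum $\Sigma^{m_0}V\otimes V^\vee$, its self-map $v\otimes1$ and its evaluation map come from a finite pointed space $W$ and maps $w\colon\Sigma^dW\to W$ and $q\colon W\to S^{m_0}$.
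Let $X^W$ denote the pointed mapping space.
Assembly, followed by $w^j$ and evaluation, gives maps
\[
    W\wedge G(\Sigma^{jd}X^W)\to G(\Sigma^{jd}W\wedge X^W)\to G(X).
\]
Their adjoints $\Omega^{jd}G(\Sigma^{jd}X^W)\to G(X)^{\Sigma^{jd}W}$ are compatible as $j$ grows, where the targets are related by $w$.
So the composite
\[
    G(X^W)\to G(X)^W\to\colim_jG(X)^{\Sigma^{jd}W}
\]
factors naturally through $P_1G(X^W)=0$.
The second map is an $E$-equivalence, so the first is naturally null after smashing with $E$.
By naturality in $q$, the same holds for the composite $G(\Omega^{m_0}X)\to\Omega^{m_0}G(X)\to G(X)^W$.
The last map here is given by coevaluation, so it is naturally split injective after smashing with $E$.
\end{proof}

\begin{proposition}\label{prop:tower}
There is a natural equivalence of pro-spectra $E\otimes\cF X\simeq\{E\otimes P_k\Phi X\}_k$.
\end{proposition}
\begin{proof}
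We work in $\Pro(\Fun(\cS_*,\Sp))$.
Let $\hat P$ be the limit-preserving extension of $G\mapsto\{P_kG\}_k$ to this category.

Write $S^m_\bullet=\Delta^m/\partial\Delta^m$.
Then $\Omega^mCX$ is the $\Tot$-tower of $\Sigma^\infty_+\Map_*(S^m_\bullet,X)$.
The fibre of $\Tot_t\to\Tot_{t-1}$ is a finite sum of spectra $\Sigma^{-t}\Sigma^\infty X^{\wedge l}$, one for each set of $l$ non-basepoint $t$-simplices that is not contained in the image of a degeneracy.
A surjection $[t]\to[m]$ has only $m$ jumps, so $t\leq lm$.
If $X$ is $c$-connected with $c\geq m$, the tower converges to $\Sigma^\infty_+\Omega^mX$, by convergence of the Anderson spectral sequence \cite{Bou87}.
For $s\geq mk$, the fibre of $\Sigma^\infty_+\Omega^mX\to\Tot_s$ is then $(k+1)(c+1-m)$-connective.
So this map is a $P_k$-equivalence by \cite[Prop.~1.6]{Goo03}.
Each $\Tot_s$ is a polynomial functor, and hence the map $\Sigma^\infty\Omega^m\to\overline{\Omega^mC}$ exhibits its target as $\hat P(\Sigma^\infty\Omega^m)$.
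Taking the limit over $m$ gives
\[
    \cF\simeq\hat P\,\{\Sigma^m\Sigma^\infty\Omega^m\}_m.
\]

On the other hand, Lemma~\ref{lem:assembly} applied to the fibre of $\Phi\to P_1\Phi$ shows that
\[
    E\otimes\Phi\simeq\{E\otimes\Sigma^m\Phi\Omega^m\}_m\to\{E\otimes\Sigma^m\Sigma^\infty\Omega^m\}_m
\]
is an equivalence of pro-functors.
Now apply $\hat P$, which commutes with $E\otimes-$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that the pro-group $E_*D(\Omega^iX)$ is zero for all $i\geq0$.
Then $E_*\Phi X\to\{E_*P_k\Phi X\}_k$ is a pro-isomorphism.
Consequently $X$ is $\Phi_n$-good if $E=T(n)$, and $\Phi_{K(n)}$-good if $E=K(n)$.
\end{proposition}
\begin{proof}
Let $G_k=\fib(\Phi\to P_k\Phi)$ for $k\geq1$.
Since $\Phi$ commutes with $\Omega$, the hypothesis and Proposition~\ref{prop:tower} show that
\[
    \{E_*G_k(\Omega^{m_0}X)\}_k\to\{E_*\Omega^{m_0}G_k(X)\}_k
\]
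is a pro-isomorphism.
It is zero by Lemma~\ref{lem:assembly}.
Hence $\{E_*G_kX\}_k$ is pro-zero.

The spectra $Z$ for which $\{Z_*G_kX\}_k$ is pro-zero form a thick subcategory, and this subcategory contains $L_EV$.
For $E=T(n)$ this is because $L_EV=E$.
For $E=K(n)$ it is because $L_EV$ lies in the thick subcategory generated by $K(n)$-modules \cite[\S8]{HS99}, all of which are free.
Since $L_EV\otimes G_kX\simeq V\otimes L_EG_kX$, we obtain $V\otimes\lim_kL_EG_kX=0$.
The limit is $E$-local, so it vanishes.
\end{proof}

\section{Finite H-spaces and double loop spaces}\label{sec:finite}

This section proves Theorem~\ref{thm:A}.
In \S\ref{ssec:words} we reduce the vanishing of $E\otimes D(X)$ to a condition on commutator words.
In \S\ref{ssec:category} we verify that condition for spaces of finite category.

\subsection{Commutator words}\label{ssec:words}

Let $f\colon X\to Y$ be a pointed map, and let $\pi_f\colon F_f\to X$ be its fibre.
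The morphism of arrows induced by $f$ factors, naturally in $f$, as
\[
    (*\to X)\longrightarrow(F_f\to X)\longrightarrow(*\to Y).
\]
So the map $f_*\colon D(X)\to D(Y)$ factors naturally as
\begin{equation}\label{eq:factor}
    D(X)\to D(\pi_f)\to D(Y).
\end{equation}

\begin{definition}
The map $f$ is \emph{negligible} if $D(\pi_f)=0$.
\end{definition}

A nullhomotopic map is negligible: in that case $\pi_f$ is the projection $X\times\Omega Y\to X$, and $\cF$ preserves products.

\begin{proposition}\label{prop:words}
Let $i\colon X\to Y$ be a pointed map to a loop space.
Suppose that, for all $q$ and every word $w$ in the commutator subgroup of the free group on $q$ letters, the composite
\[
    X^q\xrightarrow{\ i^q\ }Y^q\xrightarrow{\ w\ }Y
\]
is negligible.
Then $v\otimes i_*\colon\Sigma^dV\otimes D(X)\to V\otimes D(Y)$ is null.
\end{proposition}
\begin{proof}
For a finite pointed set $S$, write $X^S=\Map_*(S,X)$.
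Let $\Fr(S)\simeq\Omega\Sigma S$ be the reduced free group on $S$, and let $\Fr'(S)$ be its commutator subgroup.
Put $R=\map(D(X),D(Y))$.
The map $S\to\Map_*(X^S,Y)$ given by $i$ extends uniquely to a map of grouplike $\E_1$-spaces out of $\Fr(S)$.
As $D$ preserves products, we obtain maps of $\Gamma$-spaces
\[
    S\to\Fr(S)\to\Map_*(X^S,Y)\to\Map\bigl(D(X^S),D(Y)\bigr)\simeq\Omega^\infty(S\wedge R).
\]
On associated spectra \cite{Seg74}, the composite gives the map $\Sph\to R$ corresponding to $i_*$.

By \eqref{eq:factor}, the restriction of $\Fr(S)\to\Map(D(X^S),D(Y))$ to $\Fr'(S)$ lifts, naturally in $S$, to the space of diagrams $D(X^S)\to Z\to D(Y)$ in which $Z$ is a zero object.
That space is contractible, so this restriction is null as a map of $\Gamma$-spaces.

Evaluate $\Fr'\to\Fr\to\Fr/\Fr'$ on a simplicial sphere $S^m$.
We get a short exact sequence of simplicial groups, whose second map is $\Omega S^{m+1}\to K(\Z,m)$ by Milnor's theorem on free simplicial groups.
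So the associated spectra form a cofibre sequence whose second map is $\Sph\to H\Z$.
Therefore $\Sph\to R$ extends over $H\Z$, and Lemma~\ref{lem:HZ} applies.
\end{proof}

If $v\otimes D(X)$ is null, then $E\otimes V\otimes D(X)=0$, and hence $E\otimes D(X)=0$.
On a homotopy commutative loop space, all commutator words are nullhomotopic.
Taking $i$ to be the identity, we conclude the following.

\begin{corollary}\label{cor:commutative}
If $Y$ is a homotopy commutative loop space, then $E\otimes D(Y)=0$.
In particular, $E\otimes D(\Omega^iX)=0$ for every H-space $X$ and every $i\geq1$.
\end{corollary}

\subsection{Spaces of finite category}\label{ssec:category}

Call a local system of spectra \emph{unipotent} if it lies in the thick subcategory generated by the constant local systems.

\begin{lemma}\label{lem:EM}
Let $\pi\colon F\to B$ be a pointed map with $B$ connected.
If the local system $b\mapsto\Sigma^\infty_+F_b$ is unipotent, then $D(\pi)=0$.
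\end{lemma}
\begin{proof}
Let $Q$ be the monad that sends a local system $L$ to the constant system on $\colim_BL$.
The systems $L$ for which $L\to\{\Tot_sQ^{\bullet+1}L\}_s$ is a pro-equivalence form a thick subcategory.
It contains the constant systems, because their resolutions are split.
For the local system in the statement, the value of $Q^{\bullet+1}L$ at the basepoint is the cobar construction $\Sigma^\infty_+(B^\bullet\times F)$.
Thus $C(\fib\pi)\to\fib C(\pi)$ is an equivalence.
Now apply $\Prim$.
\end{proof}

\begin{lemma}\label{lem:axes}
Let $X$ be a connected pointed space of finite Lusternik--Schnirelmann category.
A local system $L$ on $X^q$ that is constant on each coordinate axis is unipotent.
\end{lemma}
\begin{proof}
The space $X^{q-1}$ also has finite category, so it is covered by finitely many open sets, say $c$, with nullhomotopic inclusions.
Consider local systems on $X^{q-1}$ with values in a stable presentable $\infty$-category.
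By the usual Mayer--Vietoris argument, a composite of $c$ maps of such systems is null if each of the maps is null at the basepoint.

Let $\rho_i\colon X^q\to X^{q-1}$ omit the $i$-th coordinate.
Put $Q_i=\rho_i^*\rho_{i!}$ and $I_i=\fib(\mathrm{id}\to Q_i)$.
These functors commute with restriction to the $i$-th axis, and functors with different indices commute with each other.
If $L'$ is a constant system on the $i$-th axis, then $L'\to Q_iL'$ has a retraction that is a constant map.
So $I_iL'$ is again constant, and $I_iL'\to L'$ is null.
It follows that every map in the tower $\cdots\to I_i^2L\to I_iL\to L$ is null on the $i$-th axis.

Regard $L$ as a local system on $X^{q-1}$ with values in $\Fun(X,\Sp)$.
The first paragraph shows that $I_i^cL\to L$ is null.
Thus $L$ is a retract of $R_iL$, where $R_i$ is the cofibre of $I_i^c\to\mathrm{id}$.
As this holds for every $i$, the system $L$ is a retract of $R_1\cdots R_qL$.
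Each $R_i$ has a finite filtration with quotients $Q_iI_i^a$.
So $R_1\cdots R_qL$ has a finite filtration with quotients in the image of $Q_1\cdots Q_q$, and these are constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (b) follows from Corollary~\ref{cor:commutative} and Proposition~\ref{prop:criterion}.
For (a), the same results reduce us to proving $E\otimes D(X)=0$.
Let $i\colon X\to\Omega\Sigma X$ be the unit.
A word in the commutator subgroup has exponent sum zero in each letter, so the associated map $X^q\to\Omega\Sigma X$ is null on each axis.
It is therefore negligible, by Lemmas~\ref{lem:axes} and~\ref{lem:EM}.
By Proposition~\ref{prop:words}, the map $v\otimes i_*$ is null.
Since $X$ is a connected H-space, $i$ has a retraction.
Hence $v\otimes D(X)$ is null.
\end{proof}

\section{Arbitrary H-spaces}\label{sec:general}

Lemma~\ref{lem:axes} is not available without a finiteness hypothesis, so to prove Theorem~\ref{thm:B} we study the coalgebra $N(Y)$ directly.
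In \S\ref{ssec:rigid} we give a homological condition on it that makes $D(Y)$ acyclic.
In \S\ref{ssec:bar} and \S\ref{ssec:EMSS} we compute the Morava K-theory of $\Omega CY$, and in \S\ref{ssec:fibre} we verify the condition.

\begin{notation}
From now on $p$ is odd and $\F=\F_p$.
Let $h$ be the functor $K(n)_*(-)/(v_n-1)$, with values in $\Z/2$-graded $\F$-vector spaces; on spaces we take it unreduced.
It is homological and symmetric monoidal.

Let $\cA$ be the category of pro-objects in $\Z/2$-graded $\F$-vector spaces, and extend $h$ to $\Pro(\Sp)\to\cA$.
Cofiltered limits in $\cA$ are exact and commute with $\otimes$.
Hence spectral sequences of complete decreasing filtrations converge in $\cA$, and isomorphisms of complete filtered objects are detected on associated graded objects.
We define $\Tor$ and $\Cotor$ by the bar and cobar complexes, and write $\Tor^M=\Tor^M(\F,\F)$.

Finally, $Y$ is a connected loop space and $H=h\Omega Y$.
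As $p$ is odd, this bicommutative Hopf algebra splits as
\[
    H=A\otimes\Lambda(O),
\]
where $A$ is even and $O$ is the space of odd primitives \cite{Mas05}.
We use the objects $I$, $T_j$, $X_j$, $r_j$ and $Z_j$ attached to $A$ in Appendix~\ref{app:Hopf}.
\end{notation}

The map $C\Omega Y\to\Omega CY$ is a map of $\E_2$-group objects in $\Coalg(\Sp)$, with one multiplication coming from $Y$ and the other from $\Omega$.
So $N(Y)$ is an $\E_2$-group object, and $hN(Y)$ is a bicommutative Hopf algebra in $\cA$.

\subsection{A rigidity criterion}\label{ssec:rigid}

\begin{proposition}\label{prop:rigid}
Let $N$ be an $\E_2$-group object in $\Coalg(\Sp)$, and put $M=hN$.
If $\Tor^M_i=0$ for all $i>0$, then $h\Prim N=0$.
\end{proposition}
\begin{proof}
Put $\cP=\Pro(\Sp)$ and extend $h$ to a functor $\Ind(\cP)\to\Ind(\cA)$.
Its kernel is an accessible localising tensor ideal.
Let $\cE$ be the quotient by this ideal.
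It is stable and presentably symmetric monoidal, and $h$ is conservative on it.
We first show that $N$ becomes a strictly commutative monoid among coalgebras in $\cE$.

Regard $N$ as an $\E_2$-algebra in $\cE$, and let $\mathcal U$ be the free $\E_2$-$N$-module on the unit.
This is the factorisation homology of $N$ over an annulus \cite{Fra13}, so it is a relative tensor product $N\otimes_{N\otimes N^{\mathrm{op}}}N$.
Since $M$ is a commutative Hopf algebra, the K\"unneth spectral sequence for $h\mathcal U$ starts from
\[
    \Tor^{M\otimes M}(M,M)\cong M\otimes\Tor^M=M.
\]
Thus $\mathcal U\to N$ is an equivalence.

An $\E_2$-map $f\colon N\to R$ has a centraliser $\mathfrak Z(f)$: by definition, $\E_2$-maps $R'\to\mathfrak Z(f)$ correspond to extensions of $f$ to $R'\otimes N$.
Its underlying object is the object of $\E_2$-$N$-module maps $N\to R$ \cite[Thm.~5.3.1.30]{HA}.
So the canonical map $\mathfrak Z(f)\to R$ is an equivalence for every $f$.
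This says that $R'\otimes N$ is the coproduct of $R'$ and $N$ in $\E_2$-algebras, for every $R'$.

The $\E_2$-algebras $N^{\otimes q}$ therefore span a cocartesian monoidal subcategory.
Its forgetful functor to $\cE$ lifts symmetric monoidally to $\CAlg(\cE)$ \cite[\S2.4.3]{HA}.
Hence $N$ becomes a cocommutative coalgebra in $\CAlg(\cE)$.
The same K\"unneth spectral sequence shows that $S^1\otimes N\simeq N$ in $\CAlg(\cE)$, so all mapping spaces out of $N$ are discrete.
The tensor powers of $N$ thus span an ordinary symmetric monoidal category inside $\CAlg(\cE)$, in which $N$ is a bicommutative bialgebra.
This is the required strict structure.

Let $\mathbf N[S]$ be the reduced free commutative monoid on a finite pointed set $S$.
Let $P\in\Pro(\cE)$ be the primitives of $N$, formed in $\Coalg(\cE)$.
The strict structure gives maps of $\Gamma$-spaces
\[
    S\to\mathbf N[S]\to\Map_{\Coalg(\cE)}(N^S,N)\to\Omega^\infty\bigl(S\wedge\map(P,P)\bigr).
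\]
The spectrum associated with $\mathbf N[-]$ is $H\Z$.
By Lemma~\ref{lem:HZ} the map $v\otimes P$ is null, and hence $hP=0$ in $\Pro(\Ind(\cA))$.

Finally, let $P'\in\Pro(\cP)$ be the primitives of $N$, formed in $\Coalg(\cP)$.
Its image in $\Pro(\cE)$ is $P$, so $hP'=0$ in the full subcategory $\Pro(\cA)\subseteq\Pro(\Ind(\cA))$.
The limit of $P'$ in $\cP$ is $\Prim N$, and $h$ preserves cofiltered limits.
\end{proof}

\subsection{The bar spectral sequence}\label{ssec:bar}

Let $B_s$ be the $s$-skeleton of the bar construction $B\Omega Y\simeq Y$.
The associated spectral sequence converges to $hY$, and it is a spectral sequence of Hopf algebras \cite{RW80,Bou96}.
By Lemma~\ref{lem:Tor},
\[
    E^2=\Tor^H=\Lambda(I/I^2)\otimes\Gamma(O\oplus Z_1).
\]
Here $I/I^2$ has filtration $1$ and odd total degree.
The spaces $O$ and $Z_1$ have even total degree, and filtrations $1$ and $2$ respectively.
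Write $\Gamma_{<p^j}(b)$ for the span of the divided powers $\gamma_i(b)$ with $i<p^j$.

\begin{lemma}\label{lem:bar}
There are subspaces $0=U_2\subseteq U_3\subseteq\cdots\subseteq I/I^2$ with the following properties.
\begin{itemize}
\item[\upshape(i)] The Hopf algebra $E^r$ is the tensor product of $\Lambda((I/I^2)/U_r)$ and of one factor $\Gamma(b)$ or $\Gamma_{<p^j}(b)$, with $j\geq1$, for each $b$ in a homogeneous basis of $O\oplus Z_1$.
\item[\upshape(ii)] After a change of basis among the untruncated generators, the passage to $E^{r+1}$ truncates some factors $\Gamma(b)$ at elements $\gamma_{p^j}(b)$ of filtration $r+1$.
The corresponding classes $d^r\gamma_{p^j}(b)$ form a basis of $U_{r+1}/U_r$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume (i) for $E^r$.
As a coderivation, $d^r$ is determined by its projection to the cogenerators $(I/I^2)/U_r\oplus O\oplus Z_1$.
As $d^r$ is also a derivation, this projection vanishes on decomposables.
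It vanishes in filtrations at most $2$, and the indecomposables of higher filtration are even.
So it lands in $(I/I^2)/U_r$, and it can be nonzero only in filtration $r+1$.

The indecomposables in that filtration are spanned by classes $\gamma_{p^j}(b)$ with $b$ untruncated, and these depend linearly on $b$ modulo decomposables.
Choose the basis so that the nonzero classes $y_b=d^r\gamma_{p^j}(b)$ are linearly independent.
Then $E^r$ is the tensor product of a factor with zero differential and of the complexes
\[
    \Gamma(b)\otimes\Lambda(y_b),\qquad d^r\gamma_i(b)=\gamma_{i-p^j}(b)\,y_b,
\]
because this formula defines a coderivation with the same projection.
The homology of such a complex is $\Gamma_{<p^j}(b)$.
This proves (ii), and (i) for $E^{r+1}$.
\end{proof}

Put $U=\bigcup_rU_r$.
This is the kernel of the homology suspension $I/I^2\to hY$.
Choose elements $x_\alpha\in I$ that give a basis of $I/I^2$ containing bases of $U$ and of every $X_j$.
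This is possible because the $X_j$ form an increasing chain.
Let $e_\alpha$ be the least $j$ such that the class of $x_\alpha$ lies in $X_j$, or $\infty$ if there is none.
When $e_\alpha$ is finite, we choose the representative $x_\alpha$ in $T_{e_\alpha}$.
Put $w_\alpha=2$ if the class of $x_\alpha$ lies in $U$, and $w_\alpha=1$ otherwise.

\subsection{The Eilenberg--Moore spectral sequence}\label{ssec:EMSS}

\begin{recollection}\label{rec:EM}
We have $\Omega CY=\{\Tot_s\Sigma^\infty_+Y^\bullet\}_s$.
Let $J_s$ be the fibre of $\Sigma^\infty_+\Omega Y\to\Tot_{s-1}$, so that $J_s/J_{s+1}=\Sigma^{-s}\Sigma^\infty Y^{\wedge s}$.
The group structure of $Y$ makes $J_\bullet$ a multiplicative filtration.
The resulting spectral sequence of algebras has $E_2=\Cotor_{hY}(\F,\F)$, with its usual graded-commutative product.

The map to $\Tot_s$ evaluates a loop at times $t_1\leq\dots\leq t_s$.
So $J_1\to J_1/J_2$ is a desuspension of $B_1=\Sigma\Omega Y\to Y$, and $J_2\simeq\Sigma^{-2}\Sigma^\infty Y/B_1$.
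We use two descriptions, which hold up to signs and the order of factors; neither ambiguity will matter.
\begin{itemize}
\item[(i)] The map $J_2\to J_2/J_3$ is the reduced Alexander--Whitney diagonal $\overline\Delta\colon Y/B_1\to Y\wedge Y$.
Indeed, the triangles $(t_1,t_2)\mapsto(g(t_1),g(t_2))$ give the deformation of the diagonal of $B_1$ into $B_1\vee B_1$.
\item[(ii)] The product $\mu\colon J_1\otimes J_1\to J_2$ is the inclusion of $B_2/B_1$.
Indeed, $(t_1,t_2)\mapsto g(t_1)g'(t_2)$ is the $2$-simplex with edges $g$, $g'$ and $gg'$.
\end{itemize}
\end{recollection}

By associativity, $\mu$ induces a map $I\otimes_AI\to hJ_2$, which we also call $\mu$.

\begin{lemma}\label{lem:E2}
We have $E_2=\F[\xi_\alpha]\otimes\Lambda(O\oplus Z_1)$, with $O\oplus Z_1$ in filtration $1$.
The class $\xi_\alpha$ has filtration $w_\alpha$ and detects $x_\alpha\in H$, and $O$ detects $O\subseteq H$; so these are permanent cycles.
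The boundary map sends $z\in Z_1$ to $\pm\mu(z)\in hJ_2$, and it is injective on $Z_1$.
\end{lemma}
\begin{proof}
Filter the cobar complex of $hY$ by the bar filtration.
This gives a convergent multiplicative spectral sequence starting from $\Cotor_{E^\infty}(\F,\F)$.
The divided power factor in Lemma~\ref{lem:bar} stabilises in each filtration.
So $\Cotor_{E^\infty}(\F,\F)$ is free graded-commutative on the primitives $(I/I^2)/U\oplus O\oplus Z_1$ and on the $2$-cocycles
\[
    \beta_b=\sum_{0<i<p^j}\gamma_i(b)\otimes\gamma_{p^j-i}(b),
\]
one for each truncated factor.
We lift these generators to cocycles for $hY$.

The primitives of filtration $1$ are homology suspensions, and these are primitive in $hY$.
An element $z\in Z_1$ is represented by a tensor in the kernel of $I\otimes I\to I$, so it lifts to $hB_2$.
Its image in $hY$ is primitive, because the reduced coproduct has filtration $2$ and nothing of lower filtration exists in its target.
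By Recollection~\ref{rec:EM}(ii), its boundary in $hJ_2$ is $\pm\mu(z)$.
This boundary is nonzero for $z\neq0$, since $Z_1$ injects into $E^\infty_2$.

For a truncated factor, $\gamma_{p^j}(b)\in E^r_{r+1}$ lifts to a class $\tilde\gamma\in h(B_{r+1}/B_1)$.
Its boundary $\tilde y_b\in H$ represents $y_b$.
Thus $\tilde\gamma$ gives a lift of $\tilde y_b$ to $hJ_2$.
By Recollection~\ref{rec:EM}(i), the cocycle detecting $\tilde y_b$ is $\overline\Delta\tilde\gamma$.
Its leading term for the bar filtration is the reduced coproduct of $\gamma_{p^j}(b)$, which is $\beta_b$.

So the auxiliary spectral sequence collapses, and $E_2$ is free on these lifts.
The $\tilde y_b$ give a basis of $U$.
Decomposables of $H$ map to decomposables of $E_2$ in filtration $2$, so we may replace the $\tilde y_b$ by the $x_\alpha$ with $w_\alpha=2$.
\end{proof}

Let $Z=\{Z_j\}_j\in\cA$, with the inclusions as transition maps.
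For an odd object $L$ of $\cA$, let $\hat\Lambda(L)=\prod_m\Lambda^mL$.
This is the cofree cocommutative coalgebra on $L$ in $\cA$, and it is a Hopf algebra in which $L$ is primitive.
Put $A^\wedge=\{A/I^s\}_s$ and $H^\wedge=A^\wedge\otimes\hat\Lambda(O)$.

\begin{proposition}\label{prop:Hhat}
Let $\hat H=h\Omega CY$.
There is an isomorphism $\hat H\cong H^\wedge\otimes\hat\Lambda(Z)$ of Hopf algebras under $H$, in which $Z$ is odd and is detected by the subspaces $Z_j\subseteq E_2$.
\end{proposition}
\begin{proof}
Suppose that $x\in T_j$ lifts to $\tilde x\in hJ_w$.
Then $\mu(r_j(x))$ is the image of $\tilde x^{p^j}\in hJ_{wp^j}$.
By Lemma~\ref{lem:E2}, it follows that $d_r$ vanishes on $Z_j$ for $r<p^j-1$.
It also follows that, when $e_\alpha=j$, the class $r_j(x_\alpha)$ survives until the differential
\[
    d_{w_\alpha p^j-1}\,r_j(x_\alpha)=\pm\xi_\alpha^{p^j}.
\]
These classes form a basis of $Z_j/Z_{j+1}$ by Lemma~\ref{lem:Tor}.
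Each page is thus a tensor product of Koszul complexes and a factor with zero differential.
Since $2p^j<p^{j+1}$, induction gives
\[
    E_{p^j-1}=\F[\xi_\alpha]/(\xi_\alpha^{p^{e_\alpha}}:e_\alpha<j)\otimes\Lambda(O\oplus Z_j).
\]
Passing to the limit in $\cA$, we find that $\hat H$ has a complete multiplicative filtration with
\[
    \gr\hat H=B\otimes\Lambda(O\oplus Z),\qquad B=\F[\xi_\alpha]/(\xi_\alpha^{p^{e_\alpha}}:e_\alpha<\infty).
\]

Give $A$ the multiplicative filtration generated by $I$ in degree $1$ and the preimage of $U$ in degree $2$.
It is cofinal with the $I$-adic filtration, and $A\to\hat H$ is filtered.
The $x_\alpha$ give a surjection $B\to\gr A$, whose composite with $\gr A\to\gr\hat H$ is the inclusion.
So $\gr A=B$, and we have a Hopf map $A^\wedge\to\hat H$ that realises this inclusion.

The projection $\hat H\to\gr^1\hat H\to O\oplus Z$ kills decomposables.
By cofreeness it gives a Hopf map $\hat H\to\hat\Lambda(O\oplus Z)$, which is trivial on $A^\wedge$ for reasons of parity.
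The associated graded algebra of $\hat H\otimes_{A^\wedge}\F$ is a quotient of $\Lambda(O\oplus Z)$.
Its filtration is therefore the one by powers of the augmentation ideal, and
\[
    \hat H\otimes_{A^\wedge}\F\to\hat\Lambda(O\oplus Z)
\]
is an isomorphism on associated graded objects.
Hence it is an isomorphism.

Let $\epsilon$ be the parity involution of $\hat H$ and let $\chi$ be the antipode.
The convolution $\mathrm{id}*\chi\epsilon$ is a Hopf endomorphism.
It is trivial on $A^\wedge$, and it acts by $2$ on odd indecomposables and on odd primitives.
So it factors through a Hopf map $\hat\Lambda(O\oplus Z)\to\hat H$.
Rescale the generators by $1/2$.
The resulting map $A^\wedge\otimes\hat\Lambda(O\oplus Z)\to\hat H$ is a Hopf map under $H$, and it is an isomorphism on associated graded objects.
\end{proof}

\subsection{The fibre of the Eilenberg--Moore map}\label{ssec:fibre}

\begin{proposition}\label{prop:etale}
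Let $M=hN(Y)$.
Then $\Tor^M_i=0$ for all $i>0$.
\end{proposition}
\begin{proof}
Let $\kappa=\{A^{p^a}\}_a$ be the decreasing tower of subalgebras of $p^a$-th powers.
The cobar construction for $N(Y)$ gives a multiplicative spectral sequence in $\cA$ that converges to $M$.
By Proposition~\ref{prop:Hhat} and Lemma~\ref{lem:Cotor}, it starts from
\[
    \Cotor_{\hat H}(H,\F)=\kappa\otimes\mathrm{Sym}(Z).
\]
This lies in even total degree.
So $M$ is even, and it has a complete multiplicative filtration with $\gr^qM=\kappa\otimes\mathrm{Sym}^q(Z)$.

\emph{Step 1: reduction to a connecting map.}
Filtering the bar complex of $M$ gives a spectral sequence of coalgebras, which starts from $\Tor^\kappa\otimes\Lambda(Z)$ and converges to $\Tor^M$.
We have $\Tor_1^\kappa=0$, so $\Tor^\kappa=\Gamma(\Tor_2^\kappa)$ by Lemma~\ref{lem:Tor}.
The first differential is a coderivation that raises filtration by one and lowers homological degree by one.
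It is therefore determined by its component
\[
    \delta\colon\Tor_2^\kappa\to\gr^1M\otimes_\kappa\F=Z,
\]
which is the connecting map of the surjection $M\to\kappa$.
If $\delta$ is an isomorphism, the first page is the Koszul complex $\Gamma(Z)\otimes\Lambda(Z)$, whose homology is $\F$.
It remains to prove that $\delta$ is an isomorphism.

\emph{Step 2: comparison with the inverse perfection of $A$.}
Let $\varphi$ denote the $p$-th power map.
Let $A^\flat$ be the tower $\cdots\xrightarrow{\varphi}A\xrightarrow{\varphi}A$.
There is a surjection $\pi\colon A^\flat\to\kappa$, given at level $a$ by $\varphi^a$, with kernel $T=\{T_a\}_a$.
By Lemma~\ref{lem:Tor}, $\varphi$ induces zero on $\Tor^A_1$ and $\Tor^A_2$.
The five-term exact sequence of $\pi$ therefore shows that its connecting map
\[
    \Tor_2^\kappa\to\{T_a/IT_a\}_a
\]
is an isomorphism.

The map $\pi$ lifts to an algebra map $\theta\colon A^\flat\to M$.
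Indeed, $\varphi^b$ induces an algebra map $\kappa=M/F^1M\to M/F^{p^b}M$, and $\varphi$ is invertible on $A^\flat$.
The maps $\varphi^b\circ\pi\circ\varphi^{-b}$ are compatible as $b$ varies, and $\theta$ is their limit.
By naturality of connecting maps, it now suffices to show that $\theta$ induces an isomorphism $\{T_a/IT_a\}_a\to Z$.

\emph{Step 3: computation of $\theta$ on $T$.}
The square defining $N(Y)$ gives a map of ring objects
\[
    N(Y)\to\Sigma^\infty_+\Omega Y\times_{\Tot_1}\Sph=\Sph\oplus J_2.
\]
On cobar constructions, this map applies the counit of $C\Omega Y$ in cosimplicial degree one.
So its restriction to $F^1M$ is, up to sign, the composite
\[
    F^1M\to\gr^1M=\kappa\otimes Z\to Z\to hJ_2,
\]
in which the last map is the boundary map of Lemma~\ref{lem:E2}.
That map is $\pm\mu$, and it is a monomorphism.

The composite $A^\flat\to M\to\F\oplus hJ_2$ is represented at some level $a-1$ by a ring map $\theta'\colon A\to\F\oplus hJ_2$ that lifts $\varphi^{a-1}\colon A\to H$.
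At level $a$ it is then represented by $x\mapsto\theta'(x)^p$.
The product of two elements of $hJ_2$ is obtained by applying $\mu$ to their images in $hJ_1$.
So for $x\in T_a$ we have
\[
    \theta'(x)^p=\mu\bigl(x^{p^a-p^{a-1}}\otimes x^{p^{a-1}}\bigr)=\mu(r_a(x)).
\]
Hence the map $\{T_a/IT_a\}_a\to\{Z_a\}_a$ induced by $\theta$ is $\pm\{r_a\}_a$.
This map is levelwise surjective.
By Lemma~\ref{lem:Tor}, its kernel at level $a$ is the image of $T_{a-1}$.
These kernels form a pro-zero tower, because $\varphi(T_{a-1})\subseteq IT_{a-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $X$ be an H-space, with basepoint component $X_0$.
We have $\Omega X_0=\Omega X$.
We also have $\Omega CX_0\simeq\Omega CX$, since on opposite categories $CX_0$ is the localisation of $CX$ at an idempotent.
So $D(X)\simeq D(X_0)$, and this is a retract of $D(Y)$ for $Y=\Omega\Sigma X_0$.
Propositions~\ref{prop:rigid} and~\ref{prop:etale} give $hD(Y)=0$, so $K(n)_*D(X)=0$.
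By Corollary~\ref{cor:commutative} and Proposition~\ref{prop:criterion}, the space $X$ is $\Phi_{K(n)}$-good and
\[
    K(n)_*\Phi X\to\{K(n)_*P_k\Phi X\}_k
\]
is a pro-isomorphism.

In particular, this map is injective at some stage $k$.
Suppose that no single $k$ works for all H-spaces, and choose for each $k$ an H-space for which injectivity fails at stage $k$.
The product of these is an H-space having each of them as a retract.
For this product, injectivity fails at every stage, which is a contradiction.
\end{proof}

\appendix

\section{Two lemmas on commutative Hopf algebras}\label{app:Hopf}

Let $p$ be odd, and let $A$ be an ungraded bicommutative Hopf algebra over $\F=\F_p$, with augmentation ideal $I$.
We do not assume that $A$ is finitely generated.
It is, however, the filtered union of its finitely generated Hopf subalgebras.
By the structure theory of algebraic groups over a perfect field \cite[III, \S3.6]{DG70}, each of these is isomorphic as an algebra to
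\begin{equation}\label{eq:structure}
    A_0\otimes\F[y_1,\dots,y_m]/(y_1^{p^{e_1}},\dots,y_m^{p^{e_m}}),
\end{equation}
with $A_0$ smooth and all $e_i\geq1$.

Let $T_j=\{x\in A:x^{p^j}=0\}$, and let $X_j$ be the image of $T_j$ in $I/I^2$.
For $j\geq1$, define
\[
    r_j\colon T_j\to\Tor_2^A=\ker(I\otimes_AI\to I),\qquad r_j(x)=x^{p^j-1}\otimes x.
\]
Products of three or more elements of $I$ are symmetric in $I\otimes_AI$, so $r_j$ is additive.
Let $Z_j$ be its image.
We have $Z_{j+1}\subseteq Z_j$, because $r_{j+1}(x)=r_j(x^p)$.

\begin{lemma}\label{lem:Tor}
There is a natural isomorphism of Hopf algebras $\Tor^A\cong\Lambda(I/I^2)\otimes\Gamma(Z_1)$.
The kernel of $r_j$ is $IT_j+T_{j-1}$, and $r_j$ induces an isomorphism $X_j/X_{j-1}\cong Z_j/Z_{j+1}$.
\end{lemma}
\begin{proof}
The elements of $Z_1$ are primitive, so divided powers in the bar complex give a natural Hopf map $\Lambda(I/I^2)\otimes\Gamma(Z_1)\to\Tor^A$.
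All assertions are compatible with filtered colimits, so we may assume that $A$ has the form \eqref{eq:structure}.
The first assertion is then the standard calculation of $\Tor$ for smooth algebras and truncated polynomial algebras, with divided power generators $r_{e_i}(y_i)$.
The ideal $T_j$ is generated by the elements $y_i^{p^{\max(e_i-j,0)}}$.
The map $r_j$ kills $IT_j$.
It sends the $i$-th generator to $r_{e_i}(y_i)$ if $e_i\geq j$, and to zero otherwise.
The remaining assertions follow.
\end{proof}

The next lemma is a form of the calculation of infinitesimal cohomology in characteristic $p$; compare \cite{Ogu75}.
We need bounds that are independent of the number of generators, so we give a proof.

\begin{lemma}\label{lem:Cotor}
In $\cA$, the object $\Cotor_{A^\wedge}(A,\F)$ is $\{A^{p^a}\}_a$, concentrated in degree zero.
For an odd vector space $O$, we have $\Cotor_{\hat\Lambda(O)}(\Lambda(O),\F)=\F$.
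\end{lemma}
\begin{proof}
Let $K^q=A\otimes A^{\otimes q}$ be the cobar complex, filtered by the powers of the augmentation ideal of $A^{\otimes q}$.
We must compute the cohomology of the tower $\{K/F^s\}_s$.
We claim that
\begin{equation}\label{eq:claim}
    H^0(K/F^{p^a})=A^{p^a},\quad\text{and}\quad H^q(K/F^{ps})\to H^q(K/F^s)\text{ is zero for }q>0.
\end{equation}
This claim is compatible with filtered colimits, so assume that $A$ has the form \eqref{eq:structure}.

Shearing identifies $K$ with the Amitsur complex $A^{\otimes\bullet+1}$, filtered by the powers of the kernel of multiplication.
So it depends only on the algebra $A$.
If $p^b\geq s$, then $K/F^s$ is a complex of $A$-modules through the $p^b$-th power map.
For this module structure, its formation commutes with \'etale base change, as does that of $A^{p^a}$ when $b\geq a$.
Indeed, the relative Frobenius of an \'etale map is an isomorphism, and the ideal $F^1/F^s$ is nilpotent.
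A smooth algebra is Zariski locally \'etale over a polynomial ring.
We may therefore assume that $A$ is a finite tensor product of algebras $\F[y]/(y^{p^e})$ with $e\leq\infty$, and we may take each $y$ to be primitive.

As a graded coalgebra, $A$ is now a tensor product of the coalgebras spanned by $1,y^w,\dots,y^{(p-1)w}$, where $w=p^i$ and $i<e$.
Up to filtered homotopy equivalence, $K$ is the tensor product of the corresponding complexes.
Using the minimal graded resolution, the complex for such a factor $L$ is
\[
    L\xrightarrow{\ \partial\ }L\xrightarrow{\ \partial^{p-1}\ }L\xrightarrow{\ \partial\ }L\to\cdots,
\]
where $\partial$ is differentiation with respect to $y^w$.
Its terms lie in filtrations $0,w,pw,(p+1)w,\dots$.

Let $K(t,\ell)$ denote a complex $\F\xrightarrow{\cong}\F$ with source in filtration $t$ and target in filtration $t+\ell$.
Call it \emph{short} if $\ell\leq(p-1)t$, or if its source has cohomological degree zero.
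The displayed complex is the direct sum of $\F$ and short complexes.
For $\ell\leq\ell'$ we have
\[
    K(t,\ell)\otimes K(t',\ell')\cong K(t+t',\ell)\oplus K(t+t'+\ell',\ell),
\]
where the second summand begins one degree higher than the first.
So a tensor product of short complexes is a sum of short complexes.
Hence $K$ is equivalent to a sum of $\F$ and short complexes.

The complex $K(t,\ell)$ contributes to the cohomology of $K/F^s$ exactly when $t<s\leq t+\ell$, and it does so in the degree of its source.
A short complex with source in positive degree has $t+\ell\leq pt$, so it cannot contribute for both $s$ and $ps$.
In degree zero and for $s=p^a$, the monomials that contribute are those involving only factors with $w\geq p^a$.
These span $A^{p^a}$, which proves \eqref{eq:claim}.

For an exterior algebra on one odd generator, the corresponding complex is $\F\oplus\bigoplus_{t\geq0}K(t,1)$, with $K(t,1)$ beginning in degree $t$.
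The same argument then proves the second assertion.
\end{proof}

\end{document}
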